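\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Br}{\mathrm{Br}}

\begin{document}

\title{Minimal 4-manifolds with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a closed oriented topological 4-manifold with finite
fundamental group $\pi$ has $k$ copies of $S^2\times S^2$ as a connected summand.
Apart from the signature, there is one obstruction for each simple
$\Z[\pi]$-module. It is an inequality in the cohomology of $\pi$,
supplemented in marginal cases by a discriminant, an Arf invariant or a Brown
invariant. This gives the least Euler characteristic in every stable
homeomorphism class. We deduce the value of the Hausmann-Weinberger invariant
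for all finite abelian groups, a cohomological description of it for all groups
of odd order, and a criterion for a finite group to be the fundamental group of
a homology 4-sphere. Such a group need not have a balanced presentation.
\end{abstract}

\maketitle

How small can a closed 4-manifold with given fundamental group $\pi$ be?
Hausmann and Weinberger introduced the least Euler characteristic $q(\pi)$ of
such an oriented manifold, and used it to show that Kervaire's characterization
of the groups of homology spheres \cite{Ke} fails in dimension 4 \cite{HW}.
When $c.d.\pi\leq2$ Hillman showed that every $PD_4$-complex with group $\pi$
lies over a ``strongly minimal'' one, which has trivial intersection pairing and
Euler characteristic $2\chi(\pi)$. (See \cite{Hi09}.)
Nontrivial finite groups have no such orientable models.
For these groups Hambleton and Kreck showed that a manifold is determined by its
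stable homeomorphism class and its Euler characteristic, unless the latter is
the least in the class \cite{HK93}. Their theorem does not say what this least
value is. The best general estimates that we know of are due to Adem and
Hambleton \cite{AH}. They include
$\mu_2(\pi)-\mu_1(\pi)\leq q(\pi)\leq2\mu_2(\pi)$, where the $\mu_i$ are the
invariants of Swan \cite{Sw}, and they leave a gap of about a factor of 2 for
elementary abelian groups of large rank.

Here we shall find the least value, for every finite group and every stable
class of oriented topological 4-manifolds.
For a simple $\Z[\pi]$-module $V$ and a class $c\in H_4(\pi;\Z)$ let
\[
e(V)=\sum_{i=0}^2(-1)^i\dim H^i(\pi;V)\quad\mathrm{and}\quad
m_c(V)=\frac{e(V)+e(V^*)-\rho_c(V)}{\dim V},
\]
where $\rho_c(V)$ is the rank of the pairing $\langle u\cup u',c\rangle$ between
$H^2(\pi;V)$ and $H^2(\pi;V^*)$.
If the fundamental class of $M$ has image $c$ then Poincar\'e duality gives
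$\chi(M)\geq m_c(V)$, and clearly $\chi(M)\geq|\sigma(M)|+2$.
Our main result (Theorem \ref{main}) is that copies of $S^2\times S^2$ can be
split off $M$ for as long as these inequalities allow, subject only to
conditions on certain forms over finite fields in the marginal cases.
We express these conditions in terms of $c$ and the signature, except for
nontrivial self-dual modules of characteristic 2. There the obstruction is an
Arf invariant, which must be read off the intersection pairing of some
manifold in the stable class.

The first two sections fix notation, and relate the intersection pairing to the
cohomology of $\pi$. In \S3 we compute the Witt classes which arise.
In \S4 we find the hyperbolic summands of the $p$-adic completions of the
pairing, and in \S5 we show that there is no further obstruction over $\Z[\pi]$.
This holds even when what remains is a rational homology sphere.
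The main result follows in \S6. It implies that
\[
m(\pi)\leq q(\pi)\leq\max\{m(\pi)+1,4\},\quad\mathrm{where}\quad
m(\pi)=\min_c\max_V\lceil m_c(V)\rceil,
\]
and that every pair $(\chi,\sigma)$ with $\chi\equiv\sigma$ {\it mod} $(2)$,
$\chi\geq|\sigma|+2$ and $\chi\geq m(\pi)+3$ is realized.
In \S7 we compute $q(\pi)$ for all finite abelian groups (Theorem \ref{ab}),
and show that the main result is false for smooth manifolds.
In the final section we consider homology 4-spheres, and find one whose group is
finite and has no balanced presentation.

The form of the answer is suggested by Swan's formula for the sizes of minimal
resolutions \cite{Sw}, and by the work of Sawin and Wood on finite quotients of
3-manifold groups \cite{SW}. Twisted Betti numbers were used to bound $q(\pi)$
from below in \cite{HW}, and cup products in \cite{KL05,KL09}.
Arithmetic methods have long been used to split and cancel forms over
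$\Z[\pi]$, notably in \cite{HR,HK93}. The passage from algebra to topology is
due to Freedman \cite{FQ}.

\section{generalities}

Let $\pi$ be a finite group and let $\Lambda=\Z[\pi]$, with the involution
$\bar g=g^{-1}$. All 4-manifolds are closed, oriented and topological, and are
connected except in bordism arguments. Recall that
$\Omega_4^{STOP}(K(\pi,1))\cong\Omega_4^{STOP}\oplus H_4(\pi;\Z)$.
By surgery in low dimensions, each oriented or Spin bordism class over
$K(\pi,1)$ contains a manifold with fundamental group $\pi$.

A simple $\Lambda$-module $V$ is a vector space over the finite field
$F=End_\pi(V)$, of characteristic $p$, say. Dimensions and ranks shall be taken
over $F$, and $V^*=Hom_F(V,F)$. We say that $V$ is {\it orthogonal\/} if it has
a nonzero $\pi$-invariant symmetric $F$-bilinear form $b$, and we then fix such
a form. If $V$ is not orthogonal then either $V^*\not\cong V$ as
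$\Lambda$-modules, or $V$ has a nonsingular invariant form which is hermitian
with respect to a nontrivial involution of $F$, or $p$ is odd and $V$ has a
nonsingular invariant alternating form.
We write $\F_p$ for the trivial module. If $p$ does not divide $|\pi|$ then
$m_c(\F_p)=2$, while $m_c(V)=0$ for all other $V$ of characteristic $p$.
Thus $m(\pi)\geq2$, and only finitely many modules need ever be considered.

Our forms may be singular. The {\it rank\/} and {\it radical\/} of a quadratic
space $(W,Q)$ over $F$ are those of its polar form. We shall say that $W$
{\it contains $t$ planes\/} if it has a nonsingular hyperbolic subspace of
dimension $2t$, and that $W$ is {\it split\/} if it has such a subspace of
dimension equal to its rank. When $p$ is odd the Witt class $[W]$ is that of the
quotient of $W$ by its radical.

We shall also meet functions $P:W\to\Z/4\Z$ on $\F_2$-vector spaces such that
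$P(u+v)=P(u)+P(v)+2(u\cdot v)$, for some symmetric bilinear form $u\cdot v$.
A hyperbolic plane then has a basis $u,v$ with $P(u)=P(v)=0$ and $u\cdot v=1$.
If $P$ vanishes on the radical its {\it Brown invariant\/} $\Br(P)\in\Z/8\Z$ is
defined by requiring that $\Sigma_u\,i^{P(u)}$ be a positive multiple of
$(1+i)^{\Br(P)}$. Otherwise this sum is 0, and $\Br(P)$ is undefined.
A nonsingular $P$ which takes an odd value is a sum of forms
$\langle\pm1\rangle$ of rank 1, and is determined by its rank and its Brown
invariant \cite{Br,Wo}.

\begin{lemma}\label{forms}
Let $W$ have rank $2t+s$, where $t\geq0$.
\begin{enumerate}
\item A quadratic space $(W,Q)$ over $F$ contains $t$ planes if and only if
$s>0$, or $s=0$ and $W$ is split. It is split if and only if either $Q$ is
nonzero on the radical, or $Q$ induces a hyperbolic form on the quotient by the
radical.
\item If $P:W\to\Z/4\Z$ takes an odd value then $W$ contains $t$ planes if and
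only if $s>0$ and, when $\Br(P)$ is defined, $\Br(P)=\pm1$ if $s=1$ and
$\Br(P)\not=4$ if $s=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Nonsingular quadratic spaces of dimension at least 3 over $F$ are isotropic,
which gives the first assertion. If $Q$ is nonzero on the radical then $p=2$ and
$Q$ maps the radical onto $F$. We may then make $Q$ vanish on each member of a
symplectic basis for a complement to the radical, by adding elements of the
radical. This gives (1).

In (2) the bilinear form is not alternating, and so it has a nonsingular
alternating subspace of dimension $2t$ if and only if $s>0$.
If $P$ is nonzero on the radical we adjust a basis for this subspace as before.
Otherwise we may factor out the radical. Then $W$ contains $t$ planes if and
only if $\Br(P)$ is a sum of $s$ terms $\pm1$.
Since $\Br(P)\equiv s$ {\it mod} $(2)$, this is the condition stated.
\end{proof}

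Let $c\in H_4(\pi;\Z)$. If $V$ is orthogonal then $b$ and $c$ determine a
symmetric bilinear form on $H^2(\pi;V)$. When $p$ is odd we write
$[H^2(\pi;V)]_c$ for its Witt class. Evaluating the Pontrjagin square on $c$
gives a function $P_c:H^2(\pi;\F_2)\to\Z/4\Z$, and we set $\Br(c)=\Br(P_c)$.

\section{the intersection pairing}

Let $M$ be a 4-manifold with fundamental group $\pi$ and signature $\sigma$, and
let $c\in H_4(\pi;\Z)$ be the image of $[M]$. Let $\Pi=\pi_2(M)$, and let
$\lambda:\Pi\times\Pi\to\Lambda$ be the intersection pairing, which is hermitian
and is linear in the first variable. Let $\Pi_0$ be the kernel of
$w_2:\Pi\to\F_2$. Thus $\Pi_0=\Pi$ if and only if the universal cover
$\widetilde M$ is Spin.

For each $x\in\Pi$ we have $\lambda(x,x)=a+\bar a+\nu$, with $a\in\Lambda$ and
$\nu$ an integer congruent to $w_2(x)$. (See Theorem 5.2 of \cite{Wa}.)
Hence if $x\in\Pi_0$ then $\lambda(x,x)=\mu(x)+\overline{\mu(x)}$, and this
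equation determines the self-intersection $\mu(x)$ in $\Lambda/\{a-\bar a\}$.
The quadratic module $(\Pi_0,\lambda,\mu)$ may be extended along any
homomorphism of rings with involution. A {\it $k$-frame\/} is a sequence
$x_1,y_1,\dots,x_k,y_k$ on which $\mu$ vanishes, and such that
\[
\lambda(x_i,x_j)=\lambda(y_i,y_j)=0\quad\mathrm{and}\quad
\lambda(x_i,y_j)=\delta_{ij}.
\]
Over $\Lambda$, $\Z_p[\pi]$ and $\Q[\pi]$ the condition on $\mu$ follows from
the others. (Here $\Z_p$ is the ring of $p$-adic integers.)

\begin{lemma}\label{fq}
$M$ is homeomorphic to $N\#k(S^2\times S^2)$ for some $N$ if and only if
$\Pi_0$ contains a $k$-frame.
\end{lemma}

\begin{proof}
This is a case of Theorem 10.3 of \cite{FQ}, since finite groups are good.
\end{proof}

For a simple module $V$ let $W(V)=\Z\otimes_\pi(\Pi_0\otimes V)$.
We pair $W(V)$ with $W(V^*)$ by
\[
(x\otimes v,\,y\otimes\phi)\mapsto\phi(\lambda(y,x)v).
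\]
If $V$ is orthogonal this is the polar form of a quadratic form on $W(V)$, with
$Q(x\otimes v)=b(v,\mu(x)v)$. Connected sum with $S^2\times S^2$ adds a
hyperbolic space to $W(V)$. Therefore, by Lemma \ref{forms}, whether $W(V)$ is
split depends only on the stable homeomorphism class of $M$.

Let $S(V)$ be the image of $\Pi\otimes V$ in $H_2(M;V)\cong H^2(M;V)$.
The pairing just defined is induced from the cup product pairing of $S(V)$ with
$S(V^*)$. The natural map from $W(V)$ to $S(V)$ is onto unless $V=\F_2$ and
$\widetilde M$ is not Spin. Let $P$ be the Pontrjagin square on $H^2(M;\F_2)$.
The image of $W(\F_2)$ is the subspace of $S(\F_2)$ on which $P$ is even, and
$P$ pulls back to $2Q$.

\begin{lemma}\label{rank}
The subspace $S(V)$ is the annihilator of $H^2(\pi;V^*)\leq H^2(M;V^*)$.
The pairing of $S(V)$ with $S(V^*)$ has rank $(\chi(M)-m_c(V))\dim V$.
\end{lemma}

\begin{proof}
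The classifying map $M\to K(\pi,1)$ is 2-connected, and so induces isomorphisms
on $H^0$ and $H^1$ and monomorphisms on $H^2$. The first assertion follows from
the exact sequence $\Pi\otimes V\to H_2(M;V)\to H_2(\pi;V)\to0$.
Let $h^i(V)=\dim H^i(\pi;V)$. By Poincar\'e duality,
\[
\dim H^2(M;V)=\chi(M)\dim V-h^0(V)-h^0(V^*)+h^1(V)+h^1(V^*),
\]
and $S(V)$ has codimension $h^2(V^*)$ in this space. The annihilator of $S(V^*)$
in $S(V)$ is $S(V)\cap H^2(\pi;V)$, which has dimension $h^2(V)-\rho_c(V)$.
The formula follows on subtracting.
\end{proof}

In particular, $\chi(M)\geq m_c(V)$. This argument applies to all oriented
$PD_4$-complexes. For groups of cohomological dimension 2 it gives the bound
$2\chi(\pi)$ which is attained by the complexes of \cite{Hi09}.

\section{witt classes}

\begin{lemma}\label{mult}
Let $V$ be a representation of $\pi$ over a field $F$ of characteristic
$\not=2$, with a nonsingular invariant symmetric form. Suppose that $\dim V=1$
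or that $F$ is finite. Then $[H^2(X;V)]=\sigma(X)[V]$ in the Witt group of $F$,
for every $4$-manifold $X$ with a map to $K(\pi,1)$.
\end{lemma}

\begin{proof}
The difference $\omega_V(X)$ between the two sides is a bordism invariant.
It is 0 if $X$ is 1-connected, since a unimodular form over $\Z$ is Witt
equivalent to a multiple of $\langle1\rangle$. Thus $\omega_V$ is a homomorphism
defined on $H_4(\pi;\Z)$, which is natural in $\pi$ and additive in $V$.
If $\dim V=1$ the action factors through $\Z/2\Z$, and so $\omega_V=0$, since
$H_4(\Z/2\Z;\Z)=0$.

If $F$ is finite its Witt group has order 4, and so we may assume that $\pi$ is
a Sylow 2-subgroup of $O(V)$. It then permutes the summands of an orthogonal
decomposition of $V$ into subspaces of dimension at most 2 \cite{CF}.
Hence $V$ is an orthogonal sum of representations induced from such subspaces.
If $V$ is induced from $U$ then $\omega_V(X)=\omega_U(X')$, where $X'$ is the
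corresponding covering space, by Shapiro's Lemma and the multiplicativity of the
signature. Thus we may assume that $\dim V=2$, and that $\pi$ is a dihedral
2-group. Now $H^5(\pi;\Z)$ has exponent 2, and so embeds in $H^5(\pi;\F_2)$,
which is detected by elementary abelian subgroups \cite{Qu}. Dually,
$H_4(\pi;\Z)$ is generated by the images of the homology of such subgroups.
On each of them $V$ is an orthogonal sum of invariant lines, and so $\omega_V=0$.
\end{proof}

\begin{lemma}\label{witt}
Let $M$, $c$ and $\sigma$ be as in \S2.
\begin{enumerate}
\item If $V$ is orthogonal and $p$ is odd then $W(V)$ is split if and only if
$[H^2(\pi;V)]_c=\sigma[V]$.
\item The Brown invariant of $P|_{S(\F_2)}$ is defined if and only if $\Br(c)$
is defined, and it is then $\sigma-\Br(c)$.
\item If $\widetilde M$ is Spin then $W(\F_2)$ is split if and only if $\Br(c)$
is undefined or $\Br(c)\equiv\sigma$ {\it mod} $(8)$.
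\end{enumerate}
\end{lemma}

\begin{proof}
In each case $S=S(V)$ and $B=H^2(\pi;V)$ are the annihilators of each other in
the nonsingular space $H^2(M;V)$, by Lemma \ref{rank}. They have the same
radical $T=S\cap B$, and $T^\perp/T$ is the orthogonal sum of $S/T$ and $B/T$.
If $p$ is odd this space is Witt equivalent to $H^2(M;V)$, and so (1) follows
from Lemma \ref{mult}. If $V=\F_2$ and $P(T)=0$ it has the same Brown invariant
as $H^2(M;\F_2)$, which is $\sigma$ {\it mod} $(8)$, by a theorem of Morita
\cite{Mo}. This gives (2). Since the Brown invariant of $2Q$ is 4 times the Arf
invariant of $Q$, (3) follows from (2) and Lemma \ref{forms}.
\end{proof}

\section{splitting at a prime}

Fix a prime $p$. Let $R=\Z_p[\pi]$, let $J$ be its Jacobson radical and let
$\Pi_p=\Z_p\otimes\Pi_0$. The next lemma is a form of Hensel's Lemma, as in
\cite{Wa73}.

\begin{lemma}\label{hensel}
If $\Pi_p/J\Pi_p$ contains a $k$-frame over $R/J$ then $\Pi_p$ contains a
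$k$-frame.
\end{lemma}

\begin{proof}
Lift the frame to columns $x=(x_i)$ and $y=(y_i)$ of elements of $\Pi_p$.
The matrix $\lambda(x,y)$ is invertible, and after changing $y$ we may assume
that it is $I$. We may write $\lambda(x,x)=X+X^*$ and $\lambda(y,y)=Y+Y^*$,
where $X$ has entries in $J^r$, for some $r\geq1$. If $x'=x-Xy$ then
$\lambda(x',x')=X'+X'^*$, where $X'=XYX^*$ has entries in $J^{2r}$.
Since $R$ is $J$-adically complete, iteration gives $x$ and $y$ with
$\lambda(x,x)=0$ and $\lambda(x,y)=I$. We then replace $y$ by $y-Yx$.
\end{proof}

\begin{lemma}\label{local}
The module $\Pi_p$ contains a $k$-frame if and only if, for each simple module
$V$ of characteristic $p$, the pairing of $W(V)$ with $W(V^*)$ has rank at least
$2k\dim V$ and, when $V$ is orthogonal, $W(V)$ contains $k\dim V$ planes.
\end{lemma}

\begin{proof}
By Lemma \ref{hensel} we may work over $R/J=\prod_VEnd_F(V)$.
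Sending $x$ to the maps $v\mapsto x\otimes v$ defines an isomorphism
\[
\Pi_p/J\Pi_p\cong\prod_VHom_F(V,W(V)),
\]
for both sides are right exact functors of $\Pi_0$, and they agree on $\Lambda$.
Thus a sequence of $2k$ elements is the same as a family of linear maps
$f_V:V^{2k}\to W(V)$. An element $a$ of $R/J$ is determined by its actions on
the modules $V$. Its class modulo $\{t-\bar t\}$ is determined by $a+\bar a$
together with the functions $b(v,av)$, for $V$ orthogonal. Hence the sequence is
a frame if and only if the maps $f_V$ pull the pairings and quadratic forms back
to those defined by the hyperbolic form on $\Lambda^{2k}$.

If $V$ is orthogonal this says that $f_V$ is an isometric embedding of a
hyperbolic quadratic space of dimension $2k\dim V$. In the other cases we must
embed a nonsingular pairing between two spaces, a nonsingular hermitian form or
a nonsingular alternating form, of this dimension. Over a finite field each of
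these is determined by its dimension, and so the only condition is on the rank.
\end{proof}

\section{from local to global}

We shall use three results on linear algebraic groups over $\Q$.
\begin{enumerate}
\item[(H)] A projective variety which is homogeneous under a connected linear
group has a rational point if it has points over $\R$ and over every $\Q_p$.
(This is due to Harder \cite{Ha}. See also \cite{Bo}.)
\item[(K)] If $H$ is semisimple and simply connected then $H^1(\Q_p,H)=1$.
(This is due to Kneser. See Theorem 6.4 of \cite{PR}.)
\item[(S)] If, moreover, no $\Q$-simple factor of $H$ has compact group of real
points then $H(\Q)$ is dense in the group of finite adelic points of $H$.
(This is strong approximation. See Theorem 7.12 of \cite{PR}.)
\end{enumerate}

\begin{theorem}\label{hasse}
Let $n=\chi(M)-2k$. If $n\geq|\sigma|+2$ and $\Pi_p$ contains a $k$-frame for
every prime $p$ then $\Pi_0$ contains a $k$-frame.
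\end{theorem}

\begin{proof}
We may assume that $k\geq1$. The algebra $\Q[\pi]$ is a product of simple
algebras $A$, each preserved by the involution, and $\Q\otimes\Pi$ is the
orthogonal sum of the nonsingular hermitian modules $\Pi_A=A\otimes_\Lambda\Pi$.
We call the factor given by the augmentation the {\it trivial\/} factor.
For it $\Pi_A=H_2(M;\Q)$. Since $\pi$ acts freely on $\widetilde M$ we have
$(\Q\otimes\Pi)\oplus\Q^2\cong\Q[\pi]^{\chi(M)}$, and so $\Pi_A$ is free of rank
$\chi(M)$ for every other factor.

If $A$ is nontrivial, of degree $d$ over its centre, let $H_A$ be the special
unitary, symplectic or spin group of $\Pi_A$, according to the type of the
involution, considered as a group over $\Q$. Over $\overline\Q$ it is a product
of copies of $SL_N$, $Sp_N$ or $Spin_N$, where $N=\chi(M)d\geq4$.
If $A$ is trivial let $H_A$ be the spin group of $H_2(M;\Q)$, unless
$\beta_2(M)=2$, in which case let $H_A=1$. Let $H=\prod H_A$.

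{\it Step 1: there is a $k$-frame $\xi$ in $\Q\otimes\Pi$.}
The $\pi$-signature of $\widetilde M$ is a bordism invariant with values in a
torsion-free group, and $H_4(\pi;\Z)$ is finite. Hence it is $\sigma$ times the
regular representation. Thus $\R\otimes\Pi$ is the orthogonal sum of a positive
and a negative definite submodule $\Pi^\pm$, with
$\Pi^\pm\oplus\R\cong\R[\pi]^{(\chi(M)\pm\sigma)/2}$.
Each contains $\R[\pi]^k$, since $n\geq|\sigma|+2$, and so $\R\otimes\Pi$
contains a $k$-frame.

For the trivial factor we now apply the Hasse-Minkowski Theorem. For the other
factors the totally isotropic submodules of $\Pi_A$ which are free of rank $k$
are the rational points of a projective variety, which is homogeneous under
$H_A$, since $2k<\chi(M)$. There is such a submodule, by (H), and a basis for it
extends to a $k$-frame.

Let $\Sigma$ be a finite set of primes such that $\xi$ lies in $\Pi_p$ for
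$p\notin\Sigma$, and choose a $k$-frame $\xi_p$ in $\Pi_p$ for each
$p\in\Sigma$. We shall arrange that $\xi_p$ lies in the orbit $H(\Q_p)\xi$.

{\it Step 2: the trivial factor.}
By Witt's Theorem there is an isometry $g_p$ of $H_2(M;\Q_p)$ which carries the
image of $\xi$ to that of $\xi_p$. After interchanging $x_1$ and $y_1$ in
$\xi_p$, if necessary, we may assume that $\det g_p=1$. Let $t_r$ be the
operation on frames which replaces $(x_1,y_1)$ by $(rx_1,r^{-1}y_1)$.
In the trivial factor it is effected by a rotation of spinor norm $r$.
Let $\theta_p\in\Q_p^\times$ represent the spinor norm of $g_p$, and let
\[
r=\prod_{p\in\Sigma}p^{v_p(\theta_p)}\quad\mathrm{and}\quad
u_p=r/\theta_p\in\Z_p^\times.
\]
Replace $\xi$ by $t_r\xi$ and $\xi_p$ by $t_{u_p}\xi_p$. This preserves the
integrality conditions, and the images of the new frames are related by a
rotation of trivial spinor norm, which lifts to the spin group.
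If $\beta_2(M)=2$ every rotation acts on the image of $\xi$ as some $t_\theta$,
and we choose $\theta_p$ so that $g_p$ acts as $t_{\theta_p}$. The images of the
new frames are then equal.

{\it Step 3: the other factors.}
The complement $\Pi_A'$ of $\xi$ in $\Pi_A$ is free of rank $n\geq2$.
Hence $H_A(\overline\Q)$ acts transitively on the $k$-frames over
$\overline\Q$. The stabilizer $H_A'$ of $\xi$ is the special unitary, symplectic
or spin group of $\Pi_A'$, and $H_A(\Q_p)$ is transitive on the frames over
$\Q_p$ provided that $H^1(\Q_p,H_A')=1$. This follows from (K), unless the
involution is of orthogonal type and $nd=2$.

In that case $d=1$ and $n=2$. Hence $\sigma=0$, and $A=\Q$, with $\pi$ acting
through a character of order 2. Then $\Pi_A=H_2(M;A)$ is hyperbolic, by Lemma
\ref{mult}. So $\Pi_A'$ is a hyperbolic plane, $H_A'$ is the multiplicative
group, and $H^1(\Q_p,H_A')=1$ by Hilbert's Theorem 90.

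{\it Step 4: approximation.}
Each $\Pi_A$ is isotropic, and so each $\Q$-simple factor of $H$ is isotropic.
(The spin group of an isotropic quadratic space of dimension 4 over $\Q$ is
$SL_2\times SL_2$, or $SL_2$ over a quadratic field.) Thus (S) applies.
For every $p$ the set $U_p$ of $g\in H(\Q_p)$ such that $g\xi$ lies in $\Pi_p$
is open. It is nonempty for $p\in\Sigma$, by Steps 2 and 3, and it contains the
stabilizer of the lattice $\Pi_p$ for $p\notin\Sigma$. Hence there is a
$g\in H(\Q)$ which lies in every $U_p$, and then $g\xi$ is a $k$-frame in $\Pi_0$.
\end{proof}

\section{minimal manifolds}

\begin{theorem}\label{main}
Let $M$ be a closed oriented topological $4$-manifold with finite fundamental
group $\pi$ and signature $\sigma$, and let $c$ be the image of $[M]$ in
$H_4(\pi;\Z)$. Let $k\geq0$ and $n=\chi(M)-2k$. Then $M$ is homeomorphic to
$N\#k(S^2\times S^2)$ for some $N$ if and only if
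\begin{enumerate}
\item $n\geq|\sigma|+2$;
\item $n\geq m_c(V)$ for every simple $\Z[\pi]$-module $V$;
\item $W(V)$ is split for every orthogonal $V$ such that $n=m_c(V)$; and
\item if $\widetilde M$ is not Spin then $s=n-m_c(\F_2)>0$ and, when $\Br(c)$ is
defined, $\sigma-\Br(c)\equiv\pm1$ {\it mod} $(8)$ if $s=1$ and
$\sigma-\Br(c)\not\equiv4$ {\it mod} $(8)$ if $s=2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition (1) is necessary, since it says that $\beta_2(N)\geq|\sigma(N)|$.
Given (1), there is such a decomposition if and only if the conditions of Lemma
\ref{local} hold for all $V$, by Lemma \ref{fq} and Theorem \ref{hasse}.

Suppose first that $V\not=\F_2$ or that $\widetilde M$ is Spin. Then the pairing
of $W(V)$ with $W(V^*)$ has rank $2k\dim V+(n-m_c(V))\dim V$, by Lemma
\ref{rank}. Hence the conditions for $V$ are equivalent to (2) and (3) for $V$,
by part (1) of Lemma \ref{forms}.

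If $\widetilde M$ is not Spin then $P$ takes an odd value on $S(\F_2)$, which
has rank $2k+s$, and $W(\F_2)$ contains $k$ planes if and only if $S(\F_2)$ does.
This is equivalent to (4), by part (2) of Lemmas \ref{forms} and \ref{witt}.
In this case (4) implies (2) and (3) for $V=\F_2$.
\end{proof}

Lemma \ref{witt} expresses (3) in terms of $c$ and $\sigma$, unless $V$ is a
nontrivial module of characteristic 2. As conditions on $n$, (1)--(4) depend
only on the stable homeomorphism class of $M$. Let $n(M)$ be the least integer
$n\equiv\sigma$ {\it mod} $(2)$ which satisfies them.

\begin{cor}\label{stable}
The Euler characteristics of the manifolds stably homeomorphic to $M$ are the
integers $n(M)+2j$ with $j\geq0$. For each $j\geq1$ there is just one such
manifold, up to homeomorphism.
\end{cor}

\begin{proof}
If $N$ is stably homeomorphic to $M$ then $n=\chi(N)$ satisfies (1)--(4), by the
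case $k=0$ of the theorem. Conversely, the theorem gives a summand $N$ of $M$
with $\chi(N)=n(M)$. The last assertion is the cancellation theorem of
\cite{HK93}.
\end{proof}

Thus $q(\pi)$ is the least of the numbers $n(M)$. There are only finitely many
stable classes with given group and signature \cite{Kr}, and so only finitely
many need be compared, by (1).

\begin{cor}\label{geog}
Let $n\equiv\sigma$ {\it mod} $(2)$ and $n\geq|\sigma|+2$. There is a
$4$-manifold with group $\pi$, signature $\sigma$ and Euler characteristic $n$
if $n\geq m(\pi)+3$, and there is none if $n<m(\pi)$. Moreover
$m(\pi)\leq q(\pi)\leq\max\{m(\pi)+1,4\}$.
\end{cor}

\begin{proof}
The lower bounds follow from (2). Choose $c$ so that $m_c(V)\leq m(\pi)$ for all
$V$. On forming sums with copies of $\pm CP^2$ we may realize $c$ and any
$\sigma$ by a manifold $M$ with group $\pi$, with $\widetilde M$ not Spin and
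with $\chi(M)$ as large as we wish. If $n>m(\pi)$ then (2) and (3) hold and
$s>0$, while if $n\geq m(\pi)+3$ then (4) holds also.

If $n=\max\{m(\pi)+1,4\}$ the signatures allowed by (1) represent at least three
of the four classes {\it mod} $(8)$ with the parity of $n$. When $\Br(c)$ is
defined it has the parity of $\rho_c(\F_2)$, and hence of $m_c(\F_2)$. So at
least two of these four classes satisfy (4), and some $\sigma$ satisfies both
conditions.
\end{proof}

In particular, every finite group is the group of a 4-manifold with positive
definite intersection form, of any given rank greater than $m(\pi)$.

\begin{cor}\label{odd}
Let $\pi$ have odd order. There is a $4$-manifold with group $\pi$, class $c$,
signature $\sigma$ and Euler characteristic $n$ if and only if
$n\equiv\sigma$ {\it mod} $(2)$, $n\geq|\sigma|+2$, $n\geq m_c(V)$ for all
simple modules $V$, and $[H^2(\pi;\F_p)]_c=\sigma\langle1\rangle$ for all odd
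primes $p$ such that $n=m_c(\F_p)$.
\end{cor}

\begin{proof}
An orthogonal simple module has a real Brauer character, and so is trivial,
since $\pi$ has odd order. Moreover $m_c(\F_2)=2$ and $\Br(c)=0$.
If $n>2$ we realize $c$ and $\sigma$ with $\widetilde M$ not Spin, and then (4)
holds, since $s=n-2\geq|\sigma|$. If $n=2$ then $\sigma=0$, and we may take $M$
to be Spin, since $c$ has odd order. In each case the result follows from
Theorem \ref{main} and Lemma \ref{witt}.
\end{proof}

The case $n=2$ determines the groups of odd order which are fundamental groups
of rational homology 4-spheres, a question studied in \cite{Te,AH}.

\section{abelian groups}

Kirk and Livingston computed $q(\pi)$ for free abelian groups \cite{KL05}, and
we shall borrow their device of assembling a 4-dimensional class from tori.
Let $f(r)=\frac12(r^2-3r+4)$. This is odd if and only if $r\equiv1$ or 2
{\it mod} $(4)$.

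Let $\pi=C_1\times\dots\times C_r$ be a product of nontrivial cyclic $p$-groups.
Let $x_i$ and $y_i$ be the classes induced from generators of $H^1(C_i;\F_p)$
and $H^2(C_i;\F_p)$. Then $H^2(\pi;\F_p)$ has a basis consisting of the $y_i$
and the products $x_ix_j$ with $i<j$. Hence
\begin{equation}\label{null}
m_c(\F_p)=f(r)+\nu_c,
\end{equation}
where $\nu_c$ is the dimension of the radical of the form on $H^2(\pi;\F_p)$.
The $y_i$ are reductions of integral torsion classes, and so their products and
Pontrjagin squares vanish on $c$. If $p=2$ then $x_i^2$ is 0 or $y_i$. So the
form is then alternating, and $m_c(\F_2)$ is even.

\begin{lemma}\label{tori}
There is a class $c\in H_4(\pi;\Z)$, represented by a Spin manifold of signature
$0$, with the following properties.
\begin{enumerate}
\item If $r\leq2$ then $m_c(\F_p)=2$. If $r\geq3$ then $m_c(\F_p)=f(r)$, unless
$p=2$ and $f(r)$ is odd, in which case $m_c(\F_2)=f(r)+1$.
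\item If $p$ is odd and $m_c(\F_p)$ is even then $[H^2(\pi;\F_p)]_c=0$.
\item If $p=2$ then $\Br(c)$ is $0$ or is undefined. It is $0$ if $f(r)$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E(i,j)$ be the class of the product of a 3-dimensional lens space with
group $C_i$ and a circle generating $C_j$. Let $T(i,j,k,l)$ be the class of the
4-torus given by generators of four distinct factors. The form determined by
$E(i,j)$ pairs $y_i$ with $x_ix_j$. The form determined by $T(i,j,k,l)$ pairs
$x_ix_j$ with $x_kx_l$, with value $\pm1$, and likewise for the other two
divisions of the indices into pairs. All other products of basis elements vanish
on these classes. If $r=1$ we take $c=0$, and if $r=2$ we take $c=E(1,2)$.

If $r\geq3$ we divide the indices into blocks of size 4, together with one block
of size 3, one of size 5 or two of size 3 if $r\equiv3$, 1 or 2 {\it mod} $(4)$,
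respectively. Order each block cyclically, and let $i^+$ be the successor of $i$.
Call a pair $ij$ {\it free\/} if neither index is the successor of the other.
Let $c$ be the sum of all the classes $E(i,i^+)$ and of the tori listed below.
The span $Y$ of the $y_i$ is totally isotropic and is paired perfectly with the
span of the $x_ix_{i^+}$. Hence we may pass to $Y^\perp/Y$ without changing
$\nu_c$, the Witt class or the Brown invariant. This space has the free pairs as
a basis. We describe its form by a graph, in which two free pairs are joined if
their product is nonzero.

(a) For a block $\{1,2,3,4\}$ take $T(1,2,3,4)$. This joins $13$ to $24$.

(b) For a block of size 5 take all five tori. These join the five free pairs of
the block in a cycle.

(c) For two blocks $\{1,2,3\}$ and $\{1',2',3'\}$ take $T(i,j,i',j')$ for $i<j$.
These join $ij'$ to $ji'$, and join $11'$, $22'$ and $33'$ in a cycle.

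(d) For any other two blocks, write one of them as $\{s,t,u,v\}$, in cyclic
order, and divide the other into runs of two or three consecutive indices.
For a run $\{1,2\}$ take $T(1,2,s,t)$ and $T(1,2,u,v)$, which give four disjoint
edges. For a run $\{1,2,3\}$ take $T(1,2,s,t)$, $T(1,3,u,v)$, $T(2,3,s,u)$ and
$T(2,3,t,v)$, which give the paths
\[
(1s,2t,3v,1u),\quad(1t,2s,3u,1v),\quad(2u,3s)\quad\mathrm{and}\quad(2v,3t).
\]

In each torus of (c) and (d) at least one of the two pairs lying within a block
is not free, and so there are no other edges. Thus each component of the graph
is a path with an even number of vertices, except that there is one cycle of odd
length if $f(r)$ is odd. Each path gives a nonsingular form, in which alternate
vertices span a totally isotropic subspace of half the dimension. The cycle gives
a form of determinant $\pm2$, whose radical when $p=2$ is spanned by the sum $z$
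of its vertices. This proves (1) and (2).

If $p=2$ and $ij$ is free then $P_c(x_ix_j)=0$, since $c$ has image 0 in
$H_4(C_i\times C_j;\Z)$. Hence the paths have Brown invariant 0. If there is a
cycle then $P_c(z)=2$, since it has an odd number of edges. This proves (3).
\end{proof}

\begin{theorem}\label{ab}
Let $\pi$ be a finite abelian group which needs exactly $r$ generators.
If $r\leq3$ then $q(\pi)=2$. If $r\geq4$ then
\[
q(\pi)=\tfrac12(r^2-3r+4)+\epsilon,
\]
where $\epsilon=1$ if $r\equiv1$ or $2$ {\it mod} $(4)$ and the Sylow
$2$-subgroup of $\pi$ needs $r$ generators, and $\epsilon=0$ otherwise.
\end{theorem}

\begin{proof}
Let $n$ be the value asserted. Then $q(\pi)\geq n$, by (\ref{null}) and the
remarks following it, applied to the Sylow subgroups. Let $c$ be the sum of the
classes given by Lemma \ref{tori} for these subgroups. Nontrivial simple modules
have no cohomology, since $\pi$ is abelian, and $n=\max_pm_c(\F_p)$.

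If $n$ is even we represent $c$ by a Spin manifold with group $\pi$ and
signature 0. The conditions of Theorem \ref{main} hold, by Lemmas \ref{witt} and
\ref{tori}.

If $n$ is odd then $r\geq5$, and the Sylow 2-subgroup needs fewer than $r$
generators. Since $f(4)=4$ and $f(r)-f(r-1)=r-2$ we have $n-m_c(\F_2)\geq3$.
If $m_c(\F_p)=n$ the form on $H^2(\pi;\F_p)$ has odd rank, and after multiplying
the $p$-primary part of $c$ by a unit we may assume that its Witt class is
$\langle1\rangle$. We represent $c$ by a manifold $M$ with $\sigma=1$ and
$\widetilde M$ not Spin, and Theorem \ref{main} applies again.
\end{proof}

(For the case $r\leq3$ compare \cite{Te,AH}.)
The restriction to topological manifolds in Theorem \ref{main} is essential,
even for the question of which pairs $(\chi,\sigma)$ occur.

\begin{cor}
There is a topological $4$-manifold with group $(\Z/2\Z)^7$, Euler
characteristic $16$ and signature $8$, but there is no smooth one.
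\end{cor}

\begin{proof}
Here $f(7)=16$. We add the $E_8$-manifold to a Spin manifold of signature 0
representing the class of Lemma \ref{tori}, and apply Theorem \ref{main} and
Lemma \ref{witt} with $n=16$. If $N$ is any manifold with these invariants then
$H^2(N;\F_2)$ has dimension 28, and so is $H^2(\pi;\F_2)$. Hence its form is
alternating and $N$ is Spin. Therefore $N$ is not smoothable, by Rokhlin's Theorem.
\end{proof}

\section{applications to homology spheres}

A finitely presentable group is the group of a homology sphere of any given
dimension greater than 4 if and only if $H_1(\pi;\Z)=H_2(\pi;\Z)=0$ \cite{Ke}.
For finite groups we can now give the corresponding criterion in dimension 4.

\begin{theorem}\label{hs}
Let $\pi$ be a finite group with $H_1(\pi;\Z)=H_2(\pi;\Z)=0$. Then $\pi$ is the
group of a topological homology $4$-sphere if and only if there is a class
$c\in H_4(\pi;\Z)$ such that
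\begin{enumerate}
\item $m_c(V)\leq2$ for every simple module $V$;
\item $[H^2(\pi;V)]_c=0$ for every orthogonal $V$ of odd characteristic with
$m_c(V)=2$; and
\item if there are nontrivial orthogonal modules $V$ of characteristic $2$ with
$m_c(V)=2$ then the spaces $W(V)$ for these modules are all split, for some Spin
manifold with group $\pi$ and signature $0$ which represents $c$.
\end{enumerate}
\end{theorem}

\begin{proof}
A 4-manifold with group $\pi$ is a homology sphere if and only if it has Euler
characteristic 2, and it is then Spin, with signature 0. Every $c$ is represented
by a Spin manifold of signature 0, since the differentials leaving $H_4(\pi;\Z)$
in the bordism spectral sequence take values in subquotients of
$H_2(\pi;\F_2)=H_1(\pi;\F_2)=0$. For any such manifold $W(\F_2)$ is split, by
Lemma \ref{witt}, since $H^2(\pi;\F_2)=0$. The result now follows from Theorem
\ref{main}, with $n=2$, and part (1) of Lemma \ref{witt}.
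\end{proof}

A perfect group with a balanced presentation is the group of a homology
4-sphere \cite{Ke}. The converse fails for infinite groups (see \cite{Hi02}),
but we know of no earlier finite counterexample.
The upper bound of \cite{AH} gives $q(\pi)=2$ only when $e(V)\leq\dim V$ for all
$V$, and the following group does not satisfy this inequality.

Let $I^*=SL(2,5)$. Since 5 is a square in $\F_{11}$, the nontrivial irreducible
characters of $A_5$ are realized by absolutely simple orthogonal
$\F_{11}[A_5]$-modules $U_3$, $U_3'$, $U_4$ and $U_5$, indexed by their
dimensions. Let $I^*$ act on $U=U_3\oplus U_3'\oplus U_5$ through $A_5$.

\begin{theorem}
The finite group $\pi=U\rtimes I^*$ is the group of a topological homology
$4$-sphere, but has no balanced presentation.
\end{theorem}

\begin{proof}
The character table of $A_5$ gives $U_3\otimes U_3'\cong U_4\oplus U_5$ and
\[
\wedge^2U\cong4U_3\oplus4U_3'\oplus4U_4\oplus3U_5.
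\]
Neither $U$ nor $\wedge^2U$ has a trivial summand, and 11 does not divide
$|I^*|$. Hence $H_1(\pi;\Z)=H_2(\pi;\Z)=0$.

Let $D=H^1(U;\F_{11})\cong U$ and let $\beta$ be the Bockstein, so that
$H^*(U;\F_{11})=\wedge^*D\otimes Sym^*(\beta D)$. The subgroup $U$ acts
trivially on each simple module $V$ of characteristic 11, and
$H^*(\pi;V)=(H^*(U;\F_{11})\otimes V)^{I^*}$. Thus if $V$ is nontrivial $e(V)$
is its multiplicity in $\wedge^2U$. In particular, $e(U_3)=4>\dim U_3$.
The 2-complex of a balanced presentation would have Euler characteristic 1, and
so would give $e(V)\leq\dim V$ for all $V$. Hence there is no such presentation.

There is a nonzero invariant trilinear form on $U_3\times U_3'\times U_5$.
Extend it to an invariant alternating 3-form $t$ on $D$ which vanishes when two
of its arguments lie in the same summand. Let $\alpha$ be the automorphism of
$D$ which multiplies the three summands by $1$, $1$ and $-2$. Define a linear
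function on $H^4(U;\F_{11})$ which is 0 on $\wedge^4D$ and on $Sym^2(\beta D)$,
and which sends $xx'\beta x''$ to $t(x,x',\alpha x'')$. Its value on
$\beta(xx'x'')$ is
\[
t(\alpha x,x',x'')+t(x,\alpha x',x'')+t(x,x',\alpha x'')=0,
\]
and so it vanishes on the image of $\beta$. Since $H_3(U;\Z)$ has exponent 11,
it is given by evaluation on an integral class. Let $c$ be the image of this
class in $H_4(\pi;\Z)$.

Both summands of $H^2(U;\F_{11})=\wedge^2D\oplus\beta D$ are totally isotropic.
The induced map from $\beta D$ to the dual of $\wedge^2D$ is injective, since it
is nonzero on each of the three nonisomorphic simple summands. Hence for each
orthogonal $V$ of characteristic 11 the form on $H^2(\pi;V)$ has Witt class 0,
and its rank is twice the multiplicity of $V$ in $U$. Therefore
\[
m_c(U_3)=m_c(U_3')=\frac{8-2}3=2,\quad m_c(U_4)=\frac84=2\quad\mathrm{and}\quad
m_c(U_5)=\frac{6-2}5,
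\]
while the other nontrivial simple modules of characteristic 11 have no cohomology.

Finally, let $V$ be a nontrivial simple module of characteristic $p\not=11$.
If $U$ acts nontrivially then $H^*(\pi;V)=0$. Otherwise
$H^i(\pi;V)=H^i(S^3/I^*;V)$ for $i\leq2$, and so $e(V)+e(V^*)=0$, by Poincar\'e
duality for $S^3/I^*$. In each case $m_c(V)\leq0$. For every prime $p$ we have
$m_c(\F_p)=2$ and $H^2(\pi;\F_p)=0$. Thus Theorem \ref{hs} applies.
\end{proof}

We do not know whether this group is the group of a smooth homology 4-sphere.

\end{document}
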